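# Segal's Stability Theorem for Kac–Moody Flag Manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the based rational curves in any flag manifold of any symmetrizable Kac–Moody group approximate its double loop space, in homotopy, up to the least of their degrees. For groups of indefinite type no stability theorem seems to have been known.

## 1. Introduction

In 1979 Segal [S] discovered that rational functions of high degree account for the low-dimensional topology of all self-maps of the sphere. For a pointed complex manifold $(Y,o)$, write $\mathrm{Rat}_d(Y)$ for the space of holomorphic maps $\mathbb P^1\to Y$ of degree $d$ that send $\infty$ to $o$. Write $\Omega^2_dY$ for the corresponding space of continuous maps. Both have the compact-open topology. A map is *$q$-connected* if it is bijective on $\pi_t$ for $t<q$ and surjective on $\pi_q$.

**Theorem [Segal].** *The inclusion $\mathrm{Rat}_d(\mathbb P^1)\to\Omega^2_d\mathbb P^1$ is $d$-connected.*

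Segal conjectured that all flag manifolds behave in a similar way. Atiyah [A] later identified framed instantons with rational curves in a loop group, which made the Atiyah–Jones conjecture a problem of the same kind. The targets in the two conjectures are flag manifolds of Kac–Moody groups, of finite and of affine type respectively. For a general Kac–Moody group there are three questions.

1. Do the spaces of rational curves converge to the double loop space?
2. Is the limit reached in a range that grows with the degree?
3. Does this hold for homotopy groups, in a range independent of the group?

They are part of the problem, posed in [BHM], of finding the most general targets that admit a stability theorem.

Gravesen [Gra] answered the first question in homology for finite-dimensional flag manifolds and for loop groups. Stability in finite type was established in [Gu, Ki, MM, BHMM2, Hu]. For loop groups it was proved for $SU(2)$ in [BHMM1], for the classical groups in [Ti], and for all their flag manifolds by Hurtubise and Murray [HM]. The finite-dimensional results were extended as follows.

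**Theorem [Boyer–Hurtubise–Milgram].** *Let $Y$ be a compact Kähler manifold on which a connected complex solvable group acts with a free open orbit. There is a constant $c(Y)>0$ such that $\mathrm{Rat}_d(Y)\to\Omega^2_dY$ is a homotopy equivalence through dimension $c(Y)\min_i d_i-\operatorname{rank}\pi_3(Y)-2$.*

The preprint [RC] treats the limit for rationally connected projective varieties. None of these results applies in indefinite type. The flag manifold is then infinite-dimensional and is not attached to a loop group. The spaces $\mathrm{Rat}_d$ may themselves be infinite-dimensional.

We answer all three questions. Let $\mathfrak g$ be a symmetrizable Kac–Moody algebra with simple roots indexed by $I$, and let $S\subset I$ be nonempty. Let $X$ be Kashiwara's flag manifold for the parabolic subalgebra whose Levi factor has simple roots $I-S$. We do not assume that this Levi factor has finite type. Degrees of maps to $X$ are vectors $d=(d_i)_{i\in S}$. Throughout, $Y$ denotes $X$ itself or, more generally, the complement in $X$ of any union of Schubert varieties of finite codimension at least two.

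**Theorem A.** *For every $d\in\mathbb N^S$, the inclusion $\mathrm{Rat}_d(Y)\to\Omega^2_dY$ is $(\min_i d_i)$-connected.*

No larger bound holds for all flag manifolds: for $\mathbb P^1$ the inclusion is not onto on $H_{d+1}(-;\mathbb Z/2)$ [CCMM].

Let $X$ be the full flag manifold, and let $K$ be the unitary form of the simply connected Kac–Moody group. Theorem A gives
$$\pi_t(\mathrm{Rat}_d(X))\cong\pi_{t+2}(K),\qquad 1\le t<\min_i d_i. \tag{1.1}$$
For example, for the hyperbolic Cartan matrix $\left(\begin{smallmatrix}2&-a\\-b&2\end{smallmatrix}\right)$, $ab>4$, and for $d_1,d_2\ge2$, we obtain
$$\pi_1(\mathrm{Rat}_d(X))\cong\mathbb Z\oplus\mathbb Z/\gcd(a,b). \tag{1.2}$$

The range in Theorem A comes from a more precise statement. There is a map $\sigma_i$ that raises $d_i$ by one, and its connectivity is bounded below in terms of $d_i$ alone.

**Theorem B.** *For every $d\in\mathbb N^S$ and $i\in S$, the map $\sigma_i:\mathrm{Rat}_d(Y)\to\mathrm{Rat}_{d+e_i}(Y)$ is $d_i$-connected.*

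Section 2 sets up the geometry and reduces both theorems to an estimate for jets. Section 3 contains the remaining proofs.

## 2. Outline of proofs

We regard a rational curve as a configuration of poles labelled by principal parts, following Segal and Gravesen [Gra]. As in [MM, BHMM1], stability comes from the codimension of the loci where the labels are complicated. We use these codimensions in a general position argument, which reduces Theorem B to Segal's theorem for $\mathbb P^1$.

We first recall the flag manifold. Let $\alpha_j$ and $\omega_j$ be the simple roots and fundamental weights, and let $W$ be the Weyl group. Let $V_i$ be the direct *product* of the weight spaces of the irreducible module of highest weight $\omega_i$. Give it the product topology, and let $v_i$ be a highest weight vector. Let $N$ be the pro-unipotent group whose Lie algebra is the product of the negative root spaces. It acts on $V_i$. So does the maximal torus, and so does a copy of $SL_2$ for each $j\in I$, with elements
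$$x_j(t)=\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad y_j(t)=\begin{pmatrix}1&0\\t&1\end{pmatrix},\qquad \dot s_j=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.$$
Put $o=([v_i])_{i\in S}$. Then
$$X=\bigsqcup_w N\dot wo\ \subset\ \prod_{i\in S}\mathbb P(V_i),$$
where $w$ runs over the shortest representatives of $W/W_{I-S}$. The Schubert varieties of finite codimension are the closures of these orbits. Thus $Y$ is an open union of orbits that includes all those with $\ell(w)\le1$. A continuous map into $X$ is *holomorphic* if the ratios of its homogeneous coordinates are.

A reduced word $w=s_{j_1}\cdots s_{j_l}$ gives coordinates on the finite-dimensional Schubert cell
$$C_w=\{x_{j_1}(t_1)\dot s_{j_1}\cdots x_{j_l}(t_l)\dot s_{j_l}\,o\}\cong\mathbb C^l .$$
We use two standard facts; see [Ka], [KS, §2], [BFG, §2] and [Ku].

**(2.1)** $X$ is stable under the torus and under each $SL_2$.

**(2.2)** $C_w$ meets $N\dot vo$ only if $v\le w$, and then in a constructible set of codimension $\ell(v)$.

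Let $\Delta_i$ be the highest weight coordinate on $V_i$. It is an $N$-invariant section of a line bundle $L_i$ on $X$, and the degree of a map $f$ is defined by $d_i=\deg f^*L_i$. The section $\Delta_i$ vanishes on $N\dot wo$ exactly when $w\omega_i\ne\omega_i$. Hence the big cell $X_0=No$ is the open set where no $\Delta_i$ vanishes.

Let $U\subset N$ be the subgroup given by the roots outside the Levi factor, so that $X_0=Uo$. The map $\xi\mapsto(\xi v_i)_{i\in S}$ is injective on $\operatorname{Lie}U$. Indeed, for $\xi\in\mathfrak g_{-\alpha}$ and $\xi'\in\mathfrak g_\alpha$, the invariant form gives $\xi'\xi v_i=(\xi',\xi)(\alpha,\omega_i)v_i$. By induction on height, the coordinates of $\log u$ are therefore polynomials in those of $uo$. So $U$ acts simply transitively on $X_0$, and both are products of copies of $\mathbb C$.

Split the roots of $U$ according to whether $w$ keeps them negative. This factors $U$ as a product of two subgroups, and yields charts
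$$N_w\times C_w\ \cong\ \dot wX_0,\qquad (n,c)\mapsto nc,\qquad N_w=N\cap\dot wU\dot w^{-1}. \tag{2.3}$$
The chart $\dot wX_0$ contains the orbit $N\dot wo$. In such a chart, the $N$-orbit of a point depends only on its $C_w$-component. So does the order of vanishing of $\Delta_i$ along a curve.

Now let $T$ be a compact polyhedron of parameters. Consider a continuous map from an open subset of $T\times\mathbb C$ to $Y$ that is holomorphic in the variable $z\in\mathbb C$. Its *poles* are the points sent outside $X_0$. We call the map *meromorphic* if its poles are isolated for each value of the parameter. The $U$-valued maps that are continuous and holomorphic in $z$ act freely on the sheaf of meromorphic maps. A section of the quotient sheaf $\mathcal P$ is a family of *configurations*.

Each pole of a configuration determines an $N$-orbit. It also has an *$i$-multiplicity* for each $i\in S$, namely the order of vanishing of $\Delta_i$. Away from the poles a configuration carries no information, so configurations with disjoint poles can be superposed. For the same reason, a family can be transported by any family of homeomorphisms of $\mathbb C$ that has the form $z\mapsto z+c(t)$ near each pole in $T\times\mathbb C$.

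**Lemma 2.4.** *Families of based rational curves in $Y$ correspond bijectively to families of configurations whose poles form a compact subset of $T\times\mathbb C$.*

*Proof.* Represent a family of configurations by meromorphic maps $f_a$ on an open cover of $T\times\mathbb P^1$, using the constant map $o$ near $\infty$. Then $f_a=u_{ab}f_b$ for a unique $U$-valued cocycle. The global based representatives correspond to the splittings of this cocycle that equal $1$ at $\infty$. Filtering by height, $U$ is an inverse limit of successive central extensions by finite-dimensional vector groups. An additive Cousin problem on $\mathbb P^1$ has exactly one solution vanishing at $\infty$, and the Cauchy integral shows that it depends continuously on parameters. Induction and passage to the limit give exactly one splitting. ∎

Let $\varepsilon_{i,a}$ be the configuration of the curve $z\mapsto y_i(1/(z-a))o$. It has a single simple pole, at $a$. We define
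$$\sigma_i(\xi)=\xi\sqcup\varepsilon_{i,a(\xi)},\qquad a(\xi)=1+\max\big(\{0\}\cup\{\operatorname{Re}z:z\text{ is a pole of }\xi\}\big).$$
The new pole can be carried around the others along a large circle. Up to homotopy, it therefore does not matter on which side it is added.

Starting from $\mathrm{Rat}_d(Y)$, apply the maps $\sigma_i$ repeatedly in cyclic order, and let $\mathrm{Rat}_\infty(Y)$ be the mapping telescope.

**Theorem C.** *Up to weak equivalence, the inclusion $\mathrm{Rat}_d(Y)\to\Omega^2_dY$ is the map $\mathrm{Rat}_d(Y)\to\mathrm{Rat}_\infty(Y)$.*

Theorems B and C imply Theorem A at once.

To prove Theorem B, fix $i\in S$. Call a pole *pure* if its orbit is $N\dot s_io$, and *impure* otherwise. Pure poles may be multiple, and they behave like the poles of a rational function. The aim is to separate them from the others.

Let $Z_d\subset\mathrm{Rat}_d(Y)$ be the open set on which all impure poles have negative real part. Its inclusion is a weak equivalence, as one sees by translating to the left. Let $Z_d^n\subset Z_d$ be the open set on which the poles with positive real part have total $i$-multiplicity at least $n$.

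**Theorem D.** *For $d_i\ge1$, the inclusion $Z^1_d\to Z_d$ is $(d_i-1)$-connected.*

We prove this by sliding pure poles to the right along horizontal lines. Call a configuration *blocked* if each of its pure poles lies on a horizontal line through an impure pole. A configuration without pure poles counts as blocked. Poles vary continuously, and poles close to a pure pole are pure. Hence the blocked configurations form a closed set.

**Theorem E.** *If $k<d_i$, every map $D^k\to\mathrm{Rat}_d(Y)$ can be moved off the blocked configurations by an arbitrarily small homotopy.*

Both Theorem C and Theorem E rest on the following estimate, in which the Cartan matrix does not appear.

**Theorem F.** *Let $\mu\ge1$. In the space of $(\mu-1)$-jets of curves in $C_w$, the jets along which $\Delta_i$ vanishes to order at least $\mu$ have complex codimension at least $\mu$.*

## 3. Details of proofs

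**Proof of Theorem B, assuming Theorem D.** Let $R_n$ be the space of configurations of degree $ne_i$ with only pure poles. It consists of the curves in
$$X^i=X_0\cup N\dot s_io=X_0\cup\dot s_iX_0 .$$
Choose a cocharacter $\chi$ with $\langle\alpha_i,\chi\rangle=0$ and $\langle\alpha_j,\chi\rangle<0$ for $j\ne i$. It commutes with $\dot s_i$. It acts with positive weight on every root coordinate of $X_0$ except that of $-\alpha_i$, which it fixes. On both charts, the action of $\chi(\tau)$ therefore extends to $\tau=0$. This gives a deformation retraction of $X^i$, through holomorphic maps, onto the line $SL_2\cdot o\cong\mathbb P^1$.

Consequently $R_n$ deformation retracts onto $\mathrm{Rat}_n(\mathbb P^1)$. On that subspace $\sigma_i$ is $f\mapsto f+1/(z-a)$, which in $\Omega^2\mathbb P^1$ is homotopic to loop sum with a map of degree one. Segal's theorem now gives
$$\sigma_i:R_n\to R_{n+1}\quad\text{is $n$-connected.} \tag{3.1}$$

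Put $m=d_i$ and $d'=d+e_i$, and let $0\le n\le m$. Let $O^n_d\subset Z^n_d$ be the open set of configurations that admit a pole-free line $\operatorname{Re}z=c>0$ with total $i$-multiplicity exactly $n$ to its right. Then
$$Z_d^n=O_d^n\cup Z_d^{n+1}. \tag{3.2}$$
Cutting along the line splits $\xi$ into a left part $\xi'$ and a right part $\xi''$, which do not depend on $c$. This embeds $O^n_d$ as an open subset of $Z_{d-ne_i}\times R_n$. Translating $\xi''$ to the right shows that the embedding is a weak equivalence of pairs
$$(O_d^n,\ O_d^n\cap Z_d^{n+1})\ \simeq\ (Z_{d-ne_i},\ Z^1_{d-ne_i})\times R_n. \tag{3.3}$$

The map $\sigma_i$ sends $O^n_d$ to $O^{n+1}_{d'}$. It extends to the product in (3.3), by adding to $\xi''$ a pole at $\max(a(\xi'),a(\xi''))$. This extension is homotopic to $1\times\sigma_i$ by a homotopy that fixes $\xi'$. Consider the squares
$$\begin{matrix}Z^1_{d-ne_i}\times R_n&\to&Z_{d-ne_i}\times R_n\\ \downarrow&&\downarrow\\ Z^1_{d-ne_i}\times R_{n+1}&\to&Z_{d-ne_i}\times R_{n+1}\end{matrix}
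\qquad\qquad
\begin{matrix}Z_d^{n+1}&\to&Z_d^n\\ \downarrow&&\downarrow\\ Z_{d'}^{n+2}&\to&Z_{d'}^{n+1}.\end{matrix}$$
Each has a *corner map*, from the homotopy pushout of its first three terms to its last.

By Theorem D and (3.1), the two factors of the left square are modelled by relative CW complexes with cells in dimensions at least $m-n$ and at least $n+1$ respectively. For $n=m$ the first condition is vacuous. The product cells have dimension at least $m+1$, so the left corner map is $m$-connected.

The open covers (3.2), for $d$ and for $d'$, give homotopy pushouts. By (3.3), the right corner map is therefore a homotopy cobase change of the left one, and it too is $m$-connected.

Both $Z_d^{m+1}$ and $Z_{d'}^{m+2}$ are empty. Descending induction on $n$ now shows that $\sigma_i:Z_d^n\to Z_{d'}^{n+1}$ is $m$-connected. Take $n=0$, and compose with $Z^1_{d'}\to Z_{d'}$, which is $m$-connected by Theorem D. ∎

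Since $\mathrm{Rat}_0(Y)$ is a point, it follows that every $\mathrm{Rat}_d(Y)$ is connected.

**Proof of Theorem D, assuming Theorem E.** The deformation below is of the kind used for configurations in a punctured disc; compare [Bi].

Let $t\mapsto\xi_t$ be a map $(D^k,S^{k-1})\to(Z_d,Z^1_d)$ with $k<d_i$. Both sets are open, so by Theorem E we may assume that no $\xi_t$ is blocked.

Call $\operatorname{Im}z$ the *level* of $z$. For each $t_0$, choose a pure pole of $\xi_{t_0}$ whose level is not that of an impure pole. Choose a continuous function $\nu:\mathbb R\to[0,1]$ that equals $1$ near this level and $0$ near all other levels of poles. For every $t$ in a neighbourhood of $t_0$:

- $\nu$ is constant near the level of each pole of $\xi_t$;
- $\nu$ vanishes at the levels of the impure poles;
- $\nu$ equals $1$ at the level of some pole.

Cover $D^k$ by $r$ such neighbourhoods, with functions $\nu_1,\dots,\nu_r$. Take a subordinate partition of unity $\rho_1,\dots,\rho_r$, and put
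$$\varphi_{t,s}(z)=z+s\sum_a\rho_a(t)\,\nu_a(\operatorname{Im}z),\qquad s\ge0.$$
These homeomorphisms are translations near the poles, so they transport the family. They fix the impure poles and move no pole to the left. We therefore obtain a homotopy of maps of pairs. For each $t$, some pole moves with speed at least $1/r$. By compactness, the whole family lies in $Z^1_d$ when $s$ is large. ∎

**Proof of Theorem E, assuming Theorem F.** Put $m=d_i$ and $|d|=\sum_jd_j$. Extend the family $f_t$ to $t\in\mathbb R^k$ by radial retraction.

Near a given parameter we can choose disjoint closed discs $B_b\subset\mathbb C$ whose interiors contain all the poles, such that $f_t$ maps each $B_b$ into one chart (2.3). Cover $D^k$ by finitely many compact sets, each having a compact neighbourhood over which such a choice is made. The choices remain valid after a small change of the family, and being unblocked is an open condition. It is therefore enough to treat one of these compact sets $T'$ at a time.

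Let $h_{b,t}:B_b\to\mathbb C^{l_b}$ be the Schubert cell component of $f_t$. Let $h^\epsilon_{b,t}$ be its mollification in $t$, with $h^0=h$. Take a cutoff function $\rho$, supported in the chosen neighbourhood and equal to $1$ near $T'$. Keep the other component of $f_t$, and replace $h_{b,t}$ by
$$h_{b,t}+\rho(t)\,(h^\epsilon_{b,t}-h_{b,t}+p_b), \tag{3.4}$$
where $p_b:\mathbb C\to\mathbb C^{l_b}$ is a polynomial of degree at most $|d|(m+1)$. For small $(\epsilon,p)$, the new local maps take values in $Y$ and have no poles near $\partial B_b$. By Lemma 2.4 they define curves of degree $d$ that depend continuously on $(t,\epsilon,p)$. Fix a small $\epsilon>0$.

Suppose that one of these curves, with $t\in T'$, is blocked. Let its distinct poles be $z_1,\dots,z_r$, where $r\le|d|$. Their $i$-multiplicities $\mu_1,\dots,\mu_r$ have sum $m$. We count the real conditions imposed on the points $z_a$ and on the $m$-jets of (3.4) at those points.

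- If $z_a$ is pure, then $\mu_a\ge1$. Theorem F gives $2\mu_a$ conditions. Having the level of an impure pole gives one more.
- If $z_a$ is impure and $\mu_a\ge2$, Theorem F gives $2\mu_a$ conditions.
- If $z_a$ is impure and $\mu_a=1$, its orbit $N\dot vo$ has $v\omega_i\ne\omega_i$ and $v\ne s_i$. Hence $\ell(v)\ge2$, and (2.2) gives $4$ conditions.
- If $\mu_a=0$, being a pole gives $2$ conditions.

In every case there are at least $2+\mu_a$ conditions. Those belonging to different poles are independent. Thus the points and jets lie in a semialgebraic set of real codimension at least $2r+m$.

By Hermite interpolation, the map that sends $(t,z_1,\dots,z_r,p)$ to these points and jets is a submersion for $t$ near $T'$. The variables $(t,z_1,\dots,z_r)$ range over a manifold of dimension $k+2r<2r+m$. By Sard's theorem, for almost every $p$ no curve over $T'$ is blocked. Choose such a $p$ close to zero. The path $(s\epsilon,sp)$, $0\le s\le1$, gives the required homotopy. ∎

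**Proof of Theorem F.** In the coordinates on $C_w$, the section $\Delta_i$ is the polynomial
$$F(t_1,\dots,t_l)=\Delta_i\big(x_{j_1}(t_1)\dot s_{j_1}\cdots x_{j_l}(t_l)\dot s_{j_l}v_i\big).$$
We find its leading term as in Knutson [Kn]. Let $F'(t_2,\dots,t_l)$ be the polynomial obtained by omitting the first letter of the word.

If $j_1\ne i$, the highest weight space is a trivial summand for the $j_1$-th $SL_2$, and $F=F'$. If $j_1=i$, the weight spaces $\omega_i$ and $\omega_i-\alpha_i$ form a two-dimensional summand, on which $x_i(t)\dot s_i$ acts by $\left(\begin{smallmatrix}t&-1\\1&0\end{smallmatrix}\right)$. Then $F=t_1F'+G(t_2,\dots,t_l)$ for some polynomial $G$. By induction, the lexicographically leading term of $F$ is
$$M=\prod_{k:\,j_k=i}t_k .$$
If this product is empty, then $F=1$ and there is nothing to prove.

Otherwise, choose positive integer weights for the $t_k$ that make $M$ the unique term of $F$ of greatest weight. Give each coefficient of the jet $t_k(z)$ the weight of $t_k$. For $a<\mu$, the part of greatest weight in the coefficient of $z^a$ in $F(t(z))$ is the coefficient of $z^a$ in $M(t(z))$.

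Passing to an initial ideal preserves dimension. Hence the locus $F(t(z))\equiv0\pmod{z^\mu}$ has dimension at most that of the locus $M(t(z))\equiv0\pmod{z^\mu}$. The latter is defined by $\sum_{j_k=i}\operatorname{ord}t_k(z)\ge\mu$. It is a finite union of linear subspaces of codimension $\mu$. ∎

This completes the proof of Theorem B.

**Proof of Theorem C.** We adapt the scanning argument of [Mc, S, Gra]. Theorem B lets us work with homotopy fibres throughout.

The spaces of germs used below are defined by their families over compact polyhedra $T$. A family of germs along $Q\subset\mathbb C$ means a germ along $T\times Q$. The homotopy type of such a space is that of its simplicial set of families over simplices. A condition is open if it defines an open subset of every $T$. By the usual subdivision argument, an open cover presents the space as the homotopy colimit of the finite intersections.

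*Step 1: comparison with continuous maps.* Let $\mathcal C$ be the sheaf of continuous maps to $Y$. Let $\mathcal X\subset\mathcal C$ consist of the maps that are locally of the form $uh$, with $h$ meromorphic and $u$ a *continuous* map to $U$. If $uh=u'h'$, then $u'^{-1}u$ is continuous, and holomorphic away from the poles. It is therefore holomorphic. So we have maps
$$\mathcal P\longleftarrow\mathcal X\longrightarrow\mathcal C .$$
The lifts to $\mathcal X$ of a family of configurations are the sections of a topological principal $U$-bundle. As $U$ is a product of copies of $\mathbb C$, such sections exist and extend from closed subsets. Hence $\mathcal X\to\mathcal P$ is a weak equivalence on each space of sections considered below. A section is called *trivial* where it is the empty configuration or the constant map $o$.

*Step 2: germs at a point.* We show that $\mathcal X\to\mathcal C$ is a weak equivalence on germs at $0$. Let $\mathcal H$ be the space of all holomorphic germs $(\mathbb C,0)\to Y$, and let $\mathcal M$ be the open subspace of meromorphic germs.

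Local meromorphic representatives of a family of germs in $\mathcal P$ can be patched, relative to a subpolyhedron. To do so, multiply the logarithms of their transition functions by cutoff functions on $T$. Thus $\mathcal M$ is weakly equivalent to the germs of $\mathcal P$, and hence to those of $\mathcal X$.

Dilation shows that $\mathcal H$ and the germs of $\mathcal C$ are both equivalent to $Y$ by evaluation. It remains to see that $\mathcal M\to\mathcal H$ is a weak equivalence. Given a family in $\mathcal H$ over $D^k$, choose $\mu$ with $2\mu>k$. Apply the perturbation (3.4), with polynomials of degree less than $\mu$. By Theorem F and Sard's theorem, an arbitrarily small homotopy makes every $\Delta_i$ vanish to order less than $\mu$ at $0$. The family then lies in $\mathcal M$. If its boundary began in $\mathcal M$, it stays there during the homotopy.

*Step 3: two fibration sequences.* Fix a section $\eta$ of $\mathcal X$ over $\mathbb C$ whose configuration is $\bigsqcup_{n\ge1}\varepsilon_{i_n,-n}$, with $i_n$ running cyclically through $S$. Take it to be trivial outside the discs of radius $1/4$ about its poles. For $\mathcal F=\mathcal P,\mathcal X,\mathcal C$ and closed $Q\subset\mathbb C$, let $\mathcal F(Q)$ be the space of germs along $Q$ that agree with $\eta$ outside a bounded set. In the coordinates $(\operatorname{Re}z,\operatorname{Im}z)$, put
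$$Q_0=[0,1]^2\ \subset\ Q_0'=[0,1]\times(-\infty,1],\qquad Q_1=[0,1]\times\mathbb R\ \subset\ Q_1'=(-\infty,1]\times\mathbb R .$$
The section $\eta$ is trivial near the first three of these sets. For $j=0,1$, let $\Phi_j^{\mathcal F}$ be the fibre of the restriction map over the trivial section:
$$\Phi_j^{\mathcal F}\longrightarrow\mathcal F(Q_j')\longrightarrow\mathcal F(Q_j). \tag{3.5}$$

The middle terms are weakly contractible. For $j=0$, translate a family upward until it is trivial along $Q_0'$. For $j=1$, a family agrees with $\eta$ near the half-plane $\operatorname{Re}z\le-n-\frac12$ for some $n$. Translate the rest of it to the right until it leaves $Q_1'$.

We claim that (3.5) is a homotopy fibre sequence. For $\mathcal C$ this follows from the homotopy extension property. By Step 1 it remains to treat $\mathcal P$. Write $E\to B$ for the restriction map. Put $y=\operatorname{Im}z$ if $j=0$, and $y=\operatorname{Re}z$ if $j=1$.

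For a finite nonempty set $A\subset(0,1)$, let $B_A\subset B$ be the open subspace with no pole on $Q_j\cap\{y\in A\}$. Let $E_A$ be its preimage. The $B_A$ cover $B$, and $B_A\cap B_{A'}=B_{A\cup A'}$. Cutting along the line $y=c$, where $c=\min A$, gives product decompositions
$$E_A=E^{<c}\times M_A,\qquad B_A=B^{<c}\times M_A .$$
Here the superscript means that all poles have $y<c$, and $M_A$ records the poles with $y>c$. The space $B^{<c}$ is contractible, by translation in the direction of decreasing $y$. So $E_A\to B_A$ has homotopy fibre $E^{<c}$.

If $A\subset A'$ and $c'=\min A'$, the induced map of homotopy fibres is
$$E^{<c'}\longrightarrow E^{<c},\qquad\xi\mapsto\xi\sqcup\zeta, \tag{3.6}$$
where $\zeta$ is a fixed configuration between the two cuts. It is enough to show that (3.6) is a weak equivalence whenever $0\le c'\le c<1$. Indeed, the squares for $A\subset A'$ are then homotopy cartesian. By Puppe's theorem [P], the map $E\to B$ of homotopy colimits then has the same homotopy fibres as the maps $E_A\to B_A$. The case $c'=0$, $\zeta=\emptyset$ identifies the homotopy fibre with $\Phi_j^{\mathcal P}=E^{<0}$.

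Let $j=0$. Translating $\zeta$ horizontally out of the strip deforms (3.6) into the inclusion. The inclusion is a weak equivalence, by downward translation.

Let $j=1$. Then $E^{<c}$ is the direct limit over $n$ of the spaces of finite configurations in the strip $-n-\frac12<\operatorname{Re}z<c$. The maps in the limit add the poles of $\eta$ one at a time, so all the degrees tend to infinity. By Lemma 2.4 and dilation, each term is weakly equivalent to $\bigsqcup_d\mathrm{Rat}_d(Y)$. Since each $\mathrm{Rat}_d(Y)$ is connected, adding $\zeta$ is homotopic to a composite of maps $\sigma_i$. By Theorem B it is $(\min_i d_i)$-connected in degree $d$. It is therefore a weak equivalence in the limit, and the claim is proved.

*Step 4: conclusion.* By Step 2 and dilation, $\mathcal X(Q_0)\to\mathcal C(Q_0)$ is a weak equivalence. By (3.5), so is $\Phi_0^{\mathcal X}\to\Phi_0^{\mathcal C}$. The space $\Phi_0^{\mathcal F}$ consists of the germs along $Q_1$ supported in $\operatorname{Im}z<0$, and downward translation shows that it is equivalent to $\mathcal F(Q_1)$. A second application of (3.5) now gives weak equivalences
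$$\Phi_1^{\mathcal P}\longleftarrow\Phi_1^{\mathcal X}\longrightarrow\Phi_1^{\mathcal C}.$$

Write $\Phi_1^{\mathcal F}=\varinjlim\mathcal F_n$, where $\mathcal F_n$ is the space of sections with compact support in $-n-\frac12<\operatorname{Re}z<0$. Consider the part of this limit that starts in degree $d$ at $n=0$. For $\mathcal P$ it is $\mathrm{Rat}_\infty(Y)$. For $\mathcal C$ the maps in the limit are loop sums with fixed loops, so it is equivalent to its first term, $\Omega^2_dY$.

Finally, let $\mathcal X_*$ be the space of based maps $\mathbb P^1\to Y$ that restrict to sections of $\mathcal X$ over $\mathbb C$. It contains both the rational curves and the first term of the limit for $\mathcal X$. By Step 1 and Lemma 2.4, all three spaces map by weak equivalences to the space of finite configurations. Thus the comparison of first terms is equivalent to the inclusion $\mathrm{Rat}_d(Y)\to\Omega^2_dY$. ∎

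Theorem A is now proved.

**Proof of (1.1) and (1.2).** Take $S=I$. The cells $C_w$ form a CW decomposition of the quotient of $K$ by its compact torus [Ku]. We check that this complex is weakly equivalent to $X$.

For a finite Bruhat order ideal $\Theta$, let $C_\Theta$ be the union of its cells, and let $X_\Theta$ be the open union of its $N$-orbits. Let $w$ be maximal in $\Theta$, and put $\Theta'=\Theta-\{w\}$. There are compatible open covers
$$C_\Theta=(C_\Theta-\{\dot wo\})\cup C_w,\qquad X_\Theta=X_{\Theta'}\cup(N_w\times C_w).$$
Their overlaps are $C_w-\{\dot wo\}$ and $N_w\times(C_w-\{\dot wo\})$. The group $N_w$ is contractible, and $C_\Theta-\{\dot wo\}$ deformation retracts onto $C_{\Theta'}$. By induction, $C_\Theta\to X_\Theta$ is a weak equivalence. Passing to the union and applying Theorem A gives (1.1).

In rank two, the four-skeleton is $S^2\vee S^2$ with two four-cells attached. By the Chevalley formula [Ku], their dual classes $\gamma,\gamma'$ satisfy
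$$\omega_1^2=a\gamma,\qquad\omega_2^2=b\gamma',\qquad\omega_1\omega_2=\gamma+\gamma',$$
up to interchanging $a$ and $b$. So $\pi_3(X)$ is the quotient of $\pi_3(S^2\vee S^2)=\mathbb Z^3$ by $(a,0,1)$ and $(0,b,1)$. This is the group in (1.2). ∎
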